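\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\col}{\mathsf{c}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{The optimal dimension of the singular set for type two doubly nonlinear parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study weak solutions $v:U\times(0,T)\to\R^m$, $U\subset\R^n$, of
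$$
D\psi(v_t)=\Div DF(Dv),
$$
where $\psi$ and $F$ are uniformly convex with bounded, continuous second derivatives. We prove that the singular set has parabolic Hausdorff dimension less than $n$, and that it is empty if $n\le2$ or $m=1$. The bound is optimal: for $n\ge3$, every number in $(n-1,n)$ is the dimension of the singular set of a solution of some such system with $F$ smooth. The examples are stationary. They therefore also show that the classical bound $n-2$ for the singular set of minimizers of smooth uniformly convex functionals cannot be lowered.
\end{abstract}

\section{Introduction}

In a doubly nonlinear evolution, the rate of change of the unknown enters the equation through a nonlinear law. Such equations model dissipative processes in materials, and their existence theory is well developed \cite{Colli,Visintin}. Solutions of systems can be singular. The aim of this paper is to find how large their singular sets can be.

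Let $U\subset\R^n$ be bounded and open, and write $U_T=U\times(0,T)$. We study solutions $v:U_T\to\R^m$ of
\begin{equation}\label{pde}
D\psi(v_t)=\Div DF(Dv).
\end{equation}
Here $\psi\in C^2(\R^m)$ and $F\in C^2(\M^{m\times n})$, where $\M^{m\times n}$ is the space of real $m\times n$ matrices. We assume throughout that
\begin{equation}\label{convex}
\theta I\le D^2\psi\le\Theta I,\qquad \lambda I\le D^2F\le\Lambda I
\end{equation}
for some positive constants $\theta,\Theta,\lambda,\Lambda$.

Weak solutions and the parabolic Hausdorff measures $\cP^s$ are recalled in Definitions \ref{weak} and \ref{haus}. H\"older spaces on space-time refer to the distance $|x-y|+|t-s|^{1/2}$. The regular and singular sets of $v$ are
$$
\cO:=\{(x,t)\in U_T:\ v_t\text{ and }Dv\text{ are continuous near }(x,t)\},\qquad \Sigma:=U_T\setminus\cO.
$$

\begin{mainthm}\label{thm1}
Let $v$ be a weak solution of \eqref{pde} in $U_T$.
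\begin{enumerate}
\item[(i)] There is $\delta=\delta(n,\theta,\Theta,\lambda,\Lambda)>0$ such that $\cP^{n-\delta}(\Sigma)=0$.
\item[(ii)] If $n\le2$ or $m=1$, then $\Sigma=\emptyset$.
\item[(iii)] We have $v_t,Dv\in C^\sigma_\loc(\cO)$ for every $\sigma\in(0,1)$. If $D^2F\in C^\alpha_\loc$ for some $\alpha\in(0,1)$, then $D^2v\in C^\alpha_\loc(\cO)$.
\end{enumerate}
\end{mainthm}

For $n\ge3$, no exponent smaller than $n$ works for all systems.

\begin{mainthm}\label{thm2}
Let $n\ge3$ and $0<d<1$. There exist an integer $m$, a Cantor set $K\subset\R^3$ of Hausdorff dimension $d$, an integrand $F\in C^\infty(\M^{m\times n})$, and a map $u\in H^2_\loc(\R^n;\R^m)$ with the following properties.
\begin{enumerate}
\item[(i)] $F$ is uniformly convex, and its derivatives of each order $\ge2$ are bounded.
\item[(ii)] $\Div DF(Du)=0$ weakly in $\R^n$.
\item[(iii)] $u$ is smooth off $K\times\R^{n-3}$, and $Du$ is unbounded near every point of this set.
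\end{enumerate}
Moreover, for this $F$ and any $\psi$ as in \eqref{convex}, the system \eqref{pde} has a weak solution in $B_2\times(0,T)$ with $0<\cP^{n-1+d}(\Sigma)<\infty$.
\end{mainthm}

Thus, for $n\ge3$, the supremum of the dimension of $\Sigma$ over all systems \eqref{pde} equals $n$ and is not attained. In our examples both $m$ and $\Lambda/\lambda$ depend on $d$. Theorem \ref{thm1} forces $\Lambda/\lambda\to\infty$ as $d\to1$. We do not know whether $m$ can be kept bounded.

The closest earlier work is Hynd's paper \cite{Hynd}. Its main theorem states that, if $D^2F$ is H\"older continuous, then $v_t$ and $D^2v$ are locally H\"older continuous off a closed set of $\cP^{n+2-2\beta}$ measure zero for some $\beta>0$; the argument takes $\beta<1/2$. Under that hypothesis his exceptional set is our $\Sigma$ (Remark \ref{same}). He raised the question of sharpness, and suggested that scalar solutions are regular everywhere. Theorems \ref{thm1} and \ref{thm2} settle both points. For $\psi(w)=|w|^2/2$, the bound $n-\delta$ is in the work of Duzaar, Mingione and Steffen \cite{DM,DMS}, and regularity in the plane is due to Ne\v cas and \v Sver\'ak \cite{NS}. See \cite{HyndTAMS} for earlier results on \eqref{pde}, including the scalar case with $D^3F$ bounded.

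The map $u$ in Theorem \ref{thm2} is a local minimizer of $\int F(Du)\,dx$. Singular sets of such minimizers have dimension less than $n-2$. The previously known examples, beginning with that of Ne\v cas \cite{Necas} and including those of \v Sver\'ak and Yan \cite{SY1,SY2} and Mooney and Savin \cite{MS}, are homogeneous and reach dimension $n-3$; see the introduction of \cite{GT} for a recent account. This corresponds to parabolic dimension $n-1$. Theorem \ref{thm2} closes the gap between $n-3$ and $n-2$, and it shows that the bound of \cite{DM,DMS} is optimal as well. Fractal singular sets were known for $x$-dependent integrands with nonstandard growth \cite{FMM,BDS}.

Theorem \ref{thm1} rests on the observation that the pair $(v_t,Dv)$ solves a quasilinear doubly nonlinear system of the \emph{first} type (compare \cite{HyndFirst}), to which the method of Giaquinta and Struwe \cite{GS} can be adapted. No third derivatives of $v$ are needed.\footnote{Proposition 3.3(ii) in the arXiv version of \cite{Hynd} asserts that $D^3v\in L^2_\loc$. This cannot hold in general, since a stationary solution in $\R^3$ with that property has a continuous gradient. Our proofs use no result of \cite{Hynd}.} For Theorem \ref{thm2} we follow the scheme of \cite{SY1,SY2}: find a quadratic null Lagrangian that is positive on differences of values of $Du$, and then extend it to a convex integrand. The new ingredients are a family of null Lagrangians of high order, which makes every $d<1$ accessible, and a multiscale construction of $u$. The latter reuses finitely many coordinates by a colouring, as in Assouad's embedding theorem \cite{Assouad}.

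\section{Weak solutions}

We use the notion of solution introduced in \cite{Hynd}, where such solutions are constructed for the Dirichlet problem.

\begin{defn}\label{weak}
A map $v\in L^2_\loc(U_T;\R^m)$ is a \emph{weak solution} of \eqref{pde} if
$$
Dv,\ v_t\in L^\infty_\loc(0,T;L^2_\loc(U)),\qquad Dv_t\in L^2_\loc(U_T),
$$
and \eqref{pde} holds in the sense of distributions in $U$ for almost every $t$.
\end{defn}

For a weak solution we write $w:=v_t$ and $A:=D^2F(Dv)$.

\begin{prop}\label{diff}
We have $D^2v\in L^\infty_\loc(0,T;L^2_\loc(U))$. Moreover, in the sense of distributions and for $i=1,\dots,n$,
\begin{align}
\partial_tD\psi(w)&=\Div(ADw),\label{eqw}\\
\Div(ADv_{x_i})&=(D\psi(w))_{x_i},\label{eqell}\\
\partial_tv_{x_i}&=\Div(ADv_{x_i})+(w-D\psi(w))_{x_i}.\label{eqpar}
\end{align}
\end{prop}

\begin{proof}
At almost every time, $v$ solves a uniformly elliptic system with right side $D\psi(w)\in L^2_\loc$. The usual difference quotient estimate gives
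$$
\int_{B_r}|D^2v|^2\,dx\le C_r\int_{B_{2r}}(1+|Dv|^2+|w|^2)\,dx\qquad(B_{2r}\Subset U).
$$
In particular $Dv\in H^1_\loc(U_T)$. Since $DF$ is $C^1$ and Lipschitz, we may differentiate \eqref{pde} by the chain rule, which gives \eqref{eqw} and \eqref{eqell}. Equation \eqref{eqpar} follows from \eqref{eqell} and $\partial_tv_{x_i}=w_{x_i}$.
\end{proof}

Set $X:=(w,v_{x_1},\dots,v_{x_n})$ and $\Psi(X):=\psi(w)+\frac12|Dv|^2$. Let $\cA=\cA(X)$ act as $D^2F(Dv)$ on each of the $n+1$ blocks of $DX$. Then \eqref{eqw} and \eqref{eqpar} read
\begin{equation}\label{system}
\partial_tD\Psi(X)=\Div(\cA DX)+f.
\end{equation}
Here $\cA$ is symmetric and, for some $\nu=\nu(\theta,\Theta,\lambda,\Lambda)\ge1$,
\begin{equation}\label{structure}
\nu^{-1}I\le D^2\Psi\le\nu I,\qquad \nu^{-1}I\le\cA\le\nu I,\qquad |f|\le\nu|DX|.
\end{equation}

\section{Local estimates}

Write $I_r=(t-r^2/2,t+r^2/2)$ and $Q_r=Q_r(x,t)=B_r(x)\times I_r$, and let $(Z)_r$ be the mean of $Z$ over $Q_r$. Put $q:=\max\{1,2n/(n+2)\}<2$.

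\begin{lem}\label{poin}
Suppose $Z_t=\Div G+f$ in $Q_r$, with $Z,DZ,G,f\in L^2(Q_r)$. Then
\begin{equation}\label{poincare}
\fint_{Q_r}|Z-(Z)_r|^2\le Cr^2\fint_{Q_r}\left(|DZ|^2+|G|^2+r^2|f|^2\right).
\end{equation}
If $r=1$, there is a constant vector $z_0$ such that, for almost every $t\in I_1$,
\begin{equation}\label{slice}
\|Z(t)-z_0\|_{L^2(B_1)}\le C\|DZ(t)\|_{L^q(B_1)}+C\int_{Q_1}(|G|+|f|).
\end{equation}
The constant $C$ depends only on $n$.
\end{lem}

\begin{proof}
Fix $\zeta\in C_c^\infty(B_1)$ with integral one and let $\bar Z(t)=\int Z(t)\zeta\,dx$. By the equation, the oscillation of $\bar Z$ on $I_1$ is at most $C\int_{Q_1}(|G|+|f|)$. By the Sobolev--Poincar\'e inequality, $\|Z(t)-\bar Z(t)\|_{L^2}\le C\|DZ(t)\|_{L^q}$. Since $q\le2$, Minkowski's inequality shows that the constant does not depend on the number of components. This proves \eqref{slice}. Squaring, integrating and scaling give \eqref{poincare}.
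\end{proof}

In the next proposition $X$ is any solution of \eqref{system}--\eqref{structure} with $X,DX\in L^2_\loc$, where $\Psi\in C^2$ and $\cA$ is only measurable. All cylinders have radius at most one and are compactly contained in the domain.

\begin{prop}\label{est}
There are $p\in(2,3)$ and $C$, depending only on $n$ and $\nu$, such that for every constant vector $c$,
\begin{align}
\esssup_{t\in I_r}\int_{B_r}|X-c|^2+\int_{Q_r}|DX|^2&\le\frac C{r^2}\int_{Q_{2r}}|X-c|^2,\label{cacc}\\
\fint_{Q_r}|X-(X)_r|^2&\le Cr^2\fint_{Q_r}|DX|^2,\label{poinX}\\
\Big(\fint_{Q_r}|DX|^p\Big)^{2/p}&\le C\fint_{Q_{4r}}|DX|^2.\label{gehring}
\end{align}
\end{prop}

\begin{proof}
1. Let $Z=D\Psi(X)$ and $z_c=D\Psi(c)$. With $\Psi^*$ the Legendre transform, put
$$
e(z)=\Psi^*(z)-\Psi^*(z_c)-c\cdot(z-z_c).
$$
Then $D^2e$ is bounded and continuous, $De(Z)=X-c$, and $e(Z)$ is comparable to $|X-c|^2$. Mollify \eqref{system} in space and time and test it with $\phi\,De(Z^\varepsilon)$, where $\phi$ is smooth with compact support. As $\varepsilon\to0$, $De(Z^\varepsilon)$ and its spatial gradient converge in $L^2_\loc$. Hence
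$$
-\int e(Z)\phi_t+\int\cA DX\cdot D\big(\phi(X-c)\big)=\int\phi f\cdot(X-c).
$$
Let $\phi$ tend to $\eta^2\mathbf 1_{\{t<t_0\}}$, where $\eta$ is a cutoff between $Q_r$ and $Q_{2r}$. Young's inequality gives \eqref{cacc}.

2. Since $D\Psi$ is bi-Lipschitz, \eqref{poinX} follows from Lemma \ref{poin} applied to $Z$.

3. For \eqref{gehring}, rescale to $r=1$; this preserves \eqref{structure}. By \eqref{slice} on $Q_2$, there is $c$ with
$$
\|X(t)-c\|_{L^2(B_2)}\le C\|DX(t)\|_{L^q(B_2)}+C\|DX\|_{L^1(Q_2)}.
$$
Together with \eqref{poinX}, this gives $|c-(X)_4|\le C\|DX\|_{L^2(Q_4)}$. So \eqref{cacc} and \eqref{poinX} imply $\|X(t)-c\|_{L^2(B_2)}\le C\|DX\|_{L^2(Q_4)}$ for almost every $t\in I_2$. Using the second bound to the power $2-q$ and the first to the power $q$, we find
$$
\int_{Q_1}|DX|^2\le C\int_{Q_2}|X-c|^2\le C\|DX\|_{L^2(Q_4)}^{2-q}\|DX\|_{L^q(Q_4)}^q.
$$
Thus, for every $\varepsilon>0$ and all admissible cylinders,
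$$
\fint_{Q_r}|DX|^2\le\varepsilon\fint_{Q_{4r}}|DX|^2+C_\varepsilon\Big(\fint_{Q_{4r}}|DX|^q\Big)^{2/q}.
$$
The parabolic Gehring lemma \cite[Proposition 1.3]{GS} states that such an inequality, with $\varepsilon=\varepsilon(n,q)$ small, implies \eqref{gehring} for some $p>2$ and $C$ depending only on $n,q,C_\varepsilon$.
\end{proof}

\section{Partial regularity}

We return to $X=(v_t,Dv)$, for which $\cA$ is a continuous function of $X$. Define
$$
E(r)=E(x,t,r):=r^2\fint_{Q_r(x,t)}|DX|^2.
$$

\begin{lem}\label{decay}
There is a constant $C_*$ with the following property. For all $L>0$ and $\tau\in(0,1/8)$ there is $\varepsilon\in(0,1)$ such that, if $Q_r\Subset U_T$, $r\le\varepsilon$, $|(X)_r|\le L$ and $E(r)\le\varepsilon$, then $E(\tau r)\le C_*\tau^2E(r)$.
\end{lem}

\begin{proof}
Let $c=(X)_r$, $B=D^2\Psi(c)$, $\cA_0=\cA(c)$ and $Y=B^{-1}D\Psi(X)$. Then $|DY|$ and $|DX|$ are comparable, and
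$$
BY_t-\Div(\cA_0DY)=\Div G+f,\qquad |G|\le C\omega|DX|,
$$
where $\omega=|\cA(X)-\cA_0|+|D^2\Psi(X)-B|$. Let $W$ solve the same linear system in $Q_{r/4}$ with zero data on the parabolic boundary. The energy estimate, H\"older's inequality and \eqref{gehring} give
$$
\fint_{Q_{r/4}}|DW|^2\le C\fint_{Q_{r/4}}(|G|^2+r^2|f|^2)\le C\mu\fint_{Q_r}|DX|^2,\quad
\mu:=r^2+\Big(\fint_{Q_r}\omega^{\frac{2p}{p-2}}\Big)^{\frac{p-2}p}.
$$
For $H=Y-W$, the map $B^{1/2}H$ solves a homogeneous strongly parabolic system with constant coefficients. Hence $\sup_{Q_{r/8}}|DH|^2\le C\fint_{Q_{r/4}}|DH|^2$. Since $\mu$ is bounded, it follows that
$$
E(\tau r)\le C(\tau^2+\tau^{-n}\mu)E(r).
$$
Now $\omega$ is bounded, $\cA$ and $D^2\Psi$ are uniformly continuous on $\{|X|\le L+1\}$, and $\fint_{Q_r}|X-c|^2\le C\varepsilon$ by \eqref{poinX}. So $\mu\le\tau^{n+2}$ when $\varepsilon$ is small.
\end{proof}

We will use Campanato's criterion \cite{DaPrato}: if $0<\sigma\le1$ and $\fint_{Q_r}|Y-(Y)_r|^2\le Cr^{2\sigma}$ for all small cylinders centred in an open set, then $Y\in C^\sigma_\loc$ there.

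\begin{prop}\label{criterion}
A point belongs to $\cO$ if and only if
\begin{equation}\label{good}
\liminf_{r\to0}E(r)=0\quad\text{and}\quad\limsup_{r\to0}|(X)_r|<\infty
\end{equation}
at that point. Moreover, $X\in C^\sigma_\loc(\cO)$ for every $\sigma\in(0,1)$.
\end{prop}

\begin{proof}
Points of $\cO$ satisfy \eqref{good} by \eqref{cacc}. Conversely, assume \eqref{good} and fix $\sigma\in(0,1)$. Choose $L>2\limsup|(X)_r|$, then $\tau\in(0,1/8)$ with $C_*\tau^2\le\tau^{2\sigma}$, and then $\varepsilon$ from Lemma \ref{decay}. By \eqref{poinX}, $|(X)_{\tau r}-(X)_r|\le C_\tau E(r)^{1/2}$. Take $\varepsilon_1\le\varepsilon$ with $C_\tau\varepsilon_1^{1/2}/(1-\tau^\sigma)\le L/2$.

There is $r\le\varepsilon$ with $E(r)<\varepsilon_1$ and $|(X)_r|<L/2$, and these inequalities persist for nearby centres. At all such centres, induction gives $|(X)_{\tau^kr}|\le L$ and $E(\tau^kr)\le\tau^{2\sigma k}\varepsilon_1$ for every $k$. By \eqref{poinX} and Campanato's criterion, $X$ is $C^\sigma$ near the point.
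\end{proof}

\begin{defn}\label{haus}
For $G\subset\R^n\times\R$ and $s\ge0$,
$$
\cP^s(G):=\lim_{\varepsilon\to0}\ \inf\Big\{\sum_ir_i^s:\ G\subset\bigcup_iQ_{r_i}(x_i,t_i),\ r_i\le\varepsilon\Big\}.
$$
\end{defn}

We recall a standard consequence of the Vitali covering lemma. If $g\in L^1_\loc$ and $0<s<n+2$, then $r^{-s}\int_{Q_r(x,t)}|g|\to0$ as $r\to0$ for $\cP^s$-almost every $(x,t)$.

\begin{proof}[Proof of Theorem \ref{thm1}(i) and (iii)]
1. Let $\delta=(p-2)/2$. At $\cP^{n-\delta}$-almost every point, $\int_{Q_r}|DX|^p\le r^{n-\delta}$ for all small $r$. At such a point,
$$
E(r)\le r^2\Big(\fint_{Q_r}|DX|^p\Big)^{2/p}\le Cr^{2-2(2+\delta)/p}=Cr^{2\delta/p}.
$$
By \eqref{poinX}, $|(X)_{r'}-(X)_r|\le Cr^{\delta/p}$ for $r/2\le r'\le r$, so the means converge. Hence \eqref{good} holds, which proves (i).

2. The first assertion of (iii) is part of Proposition \ref{criterion}. For the second we use Schauder's theorem for parabolic systems \cite{Campanato,Schlag}: if $A$ is uniformly elliptic and $A,h\in C^{\alpha'}_\loc$ with $0<\alpha'<1$, then weak solutions of $Y_t=\Div(ADY+h)$ have $DY\in C^{\alpha'}_\loc$. It applies in $\cO$ to \eqref{eqpar} with $\alpha'=\alpha/2$, so $D^2v$ is locally bounded in $\cO$. Then \eqref{eqpar}, \eqref{poincare} and Campanato's criterion show that $Dv$ is locally Lipschitz for the parabolic distance. So $A\in C^\alpha_\loc(\cO)$, and we apply Schauder's theorem again with $\alpha'=\alpha$.
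\end{proof}

\begin{rem}\label{same}
The argument in step 2 also shows that $Dv$ is continuous wherever $v_t$ and $D^2v$ are locally bounded. So, if $D^2F$ is locally H\"older continuous, $\cO$ is exactly the set of points near which $v_t$ and $D^2v$ are H\"older continuous.

The exponent in (iii) cannot be improved. Take $m=n=1$, $\psi(w)=w^2/2$, and $v=t+u(x)$ with $F'(u'(x))=x$. Then $v_{xx}=1/F''(u')$ is no more regular than $F''$.
\end{rem}

\section{Everywhere regularity}

In the plane, linear parabolic systems with measurable coefficients can have discontinuous solutions \cite{Mooney}. We therefore first show that $A$ is continuous, following the strategy of \cite{NS}.

\begin{prop}\label{plane}
If $n=2$, then $Dv$ is locally H\"older continuous in $U_T$.
\end{prop}

\begin{proof}
We consider small cylinders centred in a fixed compact set, and constants may depend on $v$. Let $\kappa=2-4/p\in(0,1)$. Since $DX\in L^p_\loc$, we have $\int_{Q_r}|DX|^2\le Cr^{2\kappa}$. So $\fint_{Q_r}|X-(X)_r|^2\le Cr^{2\kappa-2}$ by \eqref{poinX}. Summing over dyadic radii gives $|(X)_r|\le Cr^{\kappa-1}$. Then \eqref{cacc} with $c=0$ yields
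$$
\int_{B_r}|w(t)|^2\le Cr^{2\kappa}\qquad\text{for almost every }t.
$$
Test \eqref{eqell} at time $t$ with $\eta^2(v_{x_i}-c_i)$, where $\eta$ is a cutoff between $B_r$ and $B_{2r}$ and $c_i$ is the mean of $v_{x_i}$ on $B_{2r}\setminus B_r$. Poincar\'e's inequality on this annulus gives
$$
\int_{B_r}|D^2v(t)|^2\le C\int_{B_{2r}\setminus B_r}|D^2v(t)|^2+Cr^{2\kappa}.
$$
Add $C$ times the left side to both sides and iterate, using $D^2v\in L^\infty_\loc L^2_\loc$. We obtain $\int_{B_r}|D^2v(t)|^2\le Cr^{2\sigma}$ for some $\sigma\in(0,\kappa)$, uniformly in $t$. By \eqref{eqpar} and \eqref{poincare},
$$
\fint_{Q_r}|Dv-(Dv)_r|^2\le Cr^2\fint_{Q_r}(|D^2v|^2+|w|^2+1)\le Cr^{2\sigma}.\qedhere
$$
\end{proof}

The next lemma needs no smallness of $w$. Write $\Phi(w,r)=\fint_{Q_r}|w-(w)_r|^2$.

\begin{lem}\label{planedecay}
Let $n=2$. There is an integer $k\ge2$, depending only on $m,\theta,\Theta,\lambda,\Lambda$, with the following property. Suppose $w,Dw\in L^2(Q_r)$ and $w$ solves \eqref{eqw}, where $\psi$ satisfies \eqref{convex} and $A$ is symmetric with $\lambda I\le A\le\Lambda I$. If $A$ is within $1/k$ of a constant on $Q_r$, then
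$$
\Phi(w,\tau r)\le\tfrac12\Phi(w,r)\qquad\text{for some }\tau\in[1/k,1/2].
$$
\end{lem}

\begin{proof}
1. Suppose that $w_k,\psi_k,A_k$ give a counterexample for each $k$. After rescaling $w_k$ and $\psi_k$, we may assume that $r=1$, $(w_k)_1=0$, $\Phi(w_k,1)=1$ and $D\psi_k(0)=0$. Along a subsequence, $A_k$ converges uniformly to a constant $A_0$, and $D\psi_k$ converges locally uniformly to a Lipschitz, strongly monotone map $b$.

By \eqref{cacc} and the equation, $D\psi_k(w_k)$ is locally bounded in $L^2H^1$ and its time derivative is locally bounded in $L^2H^{-1}$. By the Aubin--Lions lemma, a subsequence converges in $L^2_\loc(Q_1)$. The maps $D\psi_k$ are uniformly bi-Lipschitz, so $w_k\to w$ in $L^2_\loc$, and $Dw_k\rightharpoonup Dw$ in $L^2_\loc$. The limit satisfies
\begin{equation}\label{limit}
\partial_tb(w)=\Div(A_0Dw),\qquad \Phi(w,\tau)\ge\tfrac12\quad(0<\tau\le\tfrac12).
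\end{equation}

2. Let $w_h(t)=h^{-1}\int_t^{t+h}w\,ds$. Then
$$
h^{-1}\big(b(w(t+h))-b(w(t))\big)=\Div(A_0Dw_h).
$$
Test with $\eta^2\partial_tw_h=\eta^2(w(t+h)-w(t))/h$, where $\eta\in C_c^\infty(Q_1)$. Since $A_0$ is constant and symmetric, we get
$$
\frac\theta2\int\eta^2|\partial_tw_h|^2\,dx+\frac12\frac d{dt}\int\eta^2A_0Dw_h\cdot Dw_h\,dx\le C_\eta\int_{\operatorname{supp}\eta(\cdot,t)}|Dw_h|^2\,dx.
$$
Letting $h\to0$ shows that $w_t\in L^2_\loc$ and $Dw\in L^\infty_\loc L^2_\loc$. So $\partial_tb(w)\in L^2_\loc$, and elliptic regularity gives $D^2w\in L^2_\loc$. The planar inequality $\|g\|_{L^4}^4\le C\|g\|_{L^2}^2\|g\|_{H^1}^2$ now implies $Dw\in L^4_\loc(Q_1)$. By \eqref{poincare} applied to $b(w)$,
$$
\Phi(w,\tau)\le C\tau^2\fint_{Q_\tau}|Dw|^2\le C\Big(\int_{Q_\tau}|Dw|^4\Big)^{1/2}\to0\qquad(\tau\to0).
$$
This contradicts \eqref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(ii)]
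1. Let $n=2$. By Proposition \ref{plane}, Lemma \ref{planedecay} applies to all cylinders of radius at most some $r_0$ centred in a given compact set. At each centre it produces radii $r_j$ with $r_j/k\le r_{j+1}\le r_j/2$ and $\Phi(w,r_j)\le2^{-j}\Phi(w,r_0)$. For $r_{j+1}<r\le r_j$ we have $r/r_0>k^{-j-1}$, and so
$$
\Phi(w,r)\le k^4\,2^{-j}\Phi(w,r_0)\le2k^4(r/r_0)^{\log2/\log k}\,\Phi(w,r_0).
$$
Thus $w$ is locally H\"older continuous and $\Sigma=\emptyset$. The case $n=1$ follows by adding a dummy variable and using the integrand $F(M_1)+\frac\lambda2|M_2|^2$.

2. Let $m=1$. We use the De Giorgi--Nash--Moser theorem \cite[Chapter III]{LSU}: weak solutions of a scalar equation $Y_t=\Div(aDY+h)$ are locally H\"older continuous if $a$ is bounded, measurable and uniformly elliptic and $h$ is locally bounded. By \eqref{eqw}, it applies to $Y=\psi'(w)$ with $a=A/\psi''(w)$ and $h=0$. Hence $w$ is continuous. It then applies to $Y=v_{x_i}$ by \eqref{eqpar}.
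\end{proof}

\section{Singular solutions}

We now prove Theorem \ref{thm2}, working in $\R^3$ until the last step. The goal is to find $u$ and a quadratic form $L$ such that
\begin{equation}\label{goal}
\Div DL(Du)=0,\qquad L(Du(x)-Du(y))\ge c|Du(x)-Du(y)|^2.
\end{equation}
Lemma \ref{extension} will then supply $F$. Fix $d\in(0,1)$ and choose $\gamma>0$ and $\beta$ with
\begin{equation}\label{exponents}
1+\gamma+\frac d2<\beta<\frac32.
\end{equation}

\subsection*{The Cantor set}

Let $\ell=2^{-1/d}<1/2$ and $g=1-2\ell$. For a word $a\in\{0,1\}^k$, write $|a|=k$, and let $a|j$ be its prefix of length $j$. Define
$$
p_a=(1-\ell)\sum_{j=1}^ka_j\ell^{j-1}e_1\in\R^3.
$$
Let $K\subset[0,1]e_1$ be the closure of the set of all $p_a$, and put $K_a=p_a+\ell^{|a|}K$. Then $K$ is the standard self-similar Cantor set of dimension $d$, it is the union of the $K_a$ with $|a|=k$, and
\begin{equation}\label{gap}
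\dist(K_a,K_{a'})\ge g\ell^{j-1}\qquad\text{if }a|j\ne a'|j.
\end{equation}
A ball of radius $s\ge\ell^k$ contains at most $C(s/\ell^k)^d$ points $p_a$ with $|a|=k$. Indeed, it meets a bounded number of pieces of the first level $j\ge0$ with $\ell^j\le s$, and each of these contains $2^{k-j}$ such points. We write $r(x)=\min\{1,\dist(x,K)\}$.

For a smooth map $\phi$ from $\R^3$ to a Euclidean space, set
$$
\|\phi\|:=\sup_z\,(1+|z|)^\beta\big(|\phi(z)|+|D\phi(z)|\big).
$$
Let $N\ge3$, and let $R\ge3$ be an integer with
\begin{equation}\label{memory}
2N\ell^R\le g,\qquad \ell^{\gamma R}\le\tfrac13.
\end{equation}
The \emph{colour} $\col(a)$ of a word consists of $|a|$ modulo $R$ and the last $R$ letters of $a$ (the whole word if it is shorter). There are finitely many colours, and we assign orthonormal vectors $e_\col$ to them. For $\phi\in C_c^\infty(B_N)$ define
$$
S_k\phi(x):=\ell^{-\gamma k}\sum_{|a|=k}\phi\big(\ell^{-k}(x-p_a)\big)\otimes e_{\col(a)},\qquad S\phi:=\sum_{k\ge0}S_k\phi.
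$$
The sum is locally finite off $K$. By \eqref{gap} and \eqref{memory}, two distinct words of the same length and colour give terms with disjoint supports.

In the next two lemmas, constants depend only on $d,\gamma,\beta$. It is essential that they do not depend on $N$, $R$ or the target space of $\phi$.

\begin{lem}\label{size}
For $\phi\in C_c^\infty(B_N)$ and $x\notin K$,
\begin{align}
|S_k\phi(x)|+\ell^k|DS_k\phi(x)|&\le C\|\phi\|\,\ell^{-\gamma k}\big(1+\ell^{-k}r(x)\big)^{d/2-\beta},\label{level}\\
|S\phi(x)|+r(x)|DS\phi(x)|&\le C\|\phi\|\,r(x)^{-\gamma}.\label{total}
\end{align}
\end{lem}

\begin{proof}
The nonzero terms of $S_k\phi(x)$ are mutually orthogonal, and so are those of $DS_k\phi(x)$. Counting the $p_a$ in dyadic shells about $x$, we find
$$
\sum_{|a|=k}\big(1+\ell^{-k}|x-p_a|\big)^{-2\beta}\le C\big(1+\ell^{-k}r(x)\big)^{d-2\beta}.
$$
This proves \eqref{level}. Since $\gamma>0$ and $\beta-d/2>1+\gamma$, summation over $k$ gives \eqref{total}.
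\end{proof}

Let $b=g/4$, and fix smooth functions $\chi,\chi_0:\R^3\to[0,1]$ as follows. The function $\chi$ equals one on $\{\ell b\le\dist(\cdot,K)\le b\}$ and is supported in $\{\ell b/2<\dist(\cdot,K)<2b\}$. The function $\chi_0$ equals one on $B_2$ and is supported in $B_3$. Put
$$
\Gamma_1(z)=\chi(z)(1,z),\qquad \Gamma=(\Gamma_1,\chi_0)\in C_c^\infty(B_3;\R^5),
$$
$$
\rho(x,y):=|x-y|+|S\Gamma(x)-S\Gamma(y)|.
$$
The map $S\Gamma_1$ locates a point relative to the nearest piece of $K$, while $S\chi_0$ records the address of that piece. The next lemma shows that together they control every $S\phi$.

\begin{lem}\label{twopoint}
For $\phi\in C_c^\infty(B_N)$ and $x,y\notin K$,
\begin{align}
|S\phi(x)-S\phi(y)|&\le C_1\|\phi\|\,\rho(x,y),\label{lip}\\
\min\{1,\ r(x)^{-1-\gamma}|x-y|\}&\le C_1\,\rho(x,y).\label{sep}
\end{align}
Moreover, $|S\Gamma(x)|\ge c\,r(x)^{-\gamma}$ when $r(x)\le b$.
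\end{lem}

\begin{proof}
We may assume $\dist(x,K)\le\dist(y,K)$. Write $\rho=\rho(x,y)$. If $r(x)>b$, then \eqref{sep} is clear, and \eqref{lip} follows from \eqref{total} by considering separately $|x-y|\le b/2$ and $|x-y|>b/2$. So let $r(x)\le b$. Choose $k$ and a word $a$ of length $k$ with
$$
\ell^{k+1}b<r(x)=\dist(x,K_a)\le\ell^kb.
$$
Then $z:=\ell^{-k}(x-p_a)$ satisfies $\chi(z)=1$.

1. Suppose that a word $\omega$ of length $h$ gives a nonzero term of $S\Gamma_1$ at a point $\xi$. Then $\dist(\xi,K_\omega)<g\ell^h/2$. By \eqref{gap}, $K_\omega$ is the unique piece of level $h$ nearest to $\xi$, and
$$
\ell^{h+2}b<\dist(\xi,K)<\ell^{h-1}b.
$$
So the nonzero terms at any point come from at most three consecutive levels, with one word from each, and their colours are distinct. In particular, the $\col(a)$-component of $S\Gamma_1(x)$ is $\ell^{-\gamma k}(1,z)$. This proves the last assertion.

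2. If $\rho\ge\frac{\ell b}6\ell^{-\gamma k}$, then \eqref{sep} is clear and \eqref{lip} follows from \eqref{total}. Assume the opposite inequality. Then the $\col(a)$-component of $S\Gamma_1(y)$ has first coordinate greater than $\frac12\ell^{-\gamma k}$. It therefore comes from a word $a'$ with $\col(a')=\col(a)$, and $|a'|>k-R$ by \eqref{memory}. Since $\dist(y,K)\ge r(x)$, step 1 gives $|a'|\le k+1$. Hence $|a'|=k$.

Let $z'=\ell^{-k}(y-p_{a'})$. We have $|z'|\le2$ and $|(1,z)-\chi(z')(1,z')|\le\ell^{\gamma k}\rho$, so $|z-z'|\le3\ell^{\gamma k}\rho$. The point $x':=x+p_{a'}-p_a$ thus satisfies
$$
r(x')=r(x),\qquad |x'-y|\le3\ell^{(1+\gamma)k}\rho\le\tfrac12r(x).
$$
The gradient bound in \eqref{total} yields
\begin{equation}\label{near}
|S\phi(x')-S\phi(y)|\le C\|\phi\|\rho.
\end{equation}
If $a=a'$, then $x'=x$ and both \eqref{lip} and \eqref{sep} follow.

3. Suppose $a\ne a'$, and let $j$ be the last position at which they differ. Since their colours agree, $j\le k-R$. Put $i=j+R-1<k$.

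If a word $\omega$ of length $h\ge i$ gives a nonzero term of $S\phi(x)$, then
$$
\dist(p_\omega,K_a)<2N\ell^i\le g\ell^{j-1}.
$$
So $\omega$ begins with $a|j$, by \eqref{gap}. Likewise, the words of length $h\ge i$ that contribute at $x'$ begin with $a'|j$. Replacing the prefix $a|j$ by $a'|j$ translates $p_\omega$ by $x'-x$, and it preserves the colour if $h>i$. Consequently $S_h\phi(x)=S_h\phi(x')$ for $h>i$, and \eqref{level} gives
\begin{equation}\label{upper}
|S\phi(x)-S\phi(x')|\le C\|\phi\|\ell^{-\gamma i}.
\end{equation}

4. Consider the $\col(a|i)$-component of $S\chi_0(x)-S\chi_0(x')$. Only levels congruent to $i$ modulo $R$ contribute, and those above $i$ cancel by step 3. At level $i$, the contribution at $x$ is $\ell^{-\gamma i}$, since $|x-p_{a|i}|<2\ell^i$. The contribution at $x'$ is zero, since the colour of a word of length $i$ records its $j$th letter. The levels $i-R,i-2R,\dots$ contribute at most $\ell^{-\gamma i}(\frac13+\frac19+\cdots)$ in total. Using \eqref{near} for $\Gamma$, we obtain
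$$
\tfrac12\ell^{-\gamma i}\le|S\Gamma(x)-S\Gamma(x')|\le C\rho.
$$
This proves \eqref{sep}. Together with \eqref{near} and \eqref{upper}, it proves \eqref{lip}.
\end{proof}

\subsection*{The null Lagrangian}

For $J\ge1$, let $P=(P_1,\dots,P_{4J+1})$ be an orthogonal basis, with equal norms, of the real harmonic polynomials on $\R^3$ that are homogeneous of degree $2J$. By the addition theorem for spherical harmonics, we can normalize it so that
\begin{equation}\label{addition}
|P(\xi)|^2=|\xi|^{4J}.
\end{equation}
Thus $(-\Delta)^J\phi$ and $P(D)\phi$ have the same $L^2$ norm. Nevertheless, the second can be so spread out that it is small in the norm $\|\cdot\|$. This is where we use $\beta<3/2$.

\begin{lem}\label{profile}
For every $\varepsilon>0$ there are $J\ge1$ and $\phi\in C_c^\infty(\R^3;\R^5)$ such that
$$
\|(-\Delta)^J\phi-\Gamma\|\le\varepsilon,\qquad\|P(D)\phi\|\le\varepsilon.
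$$
\end{lem}

\begin{proof}
1. Let $h(x)=(1+|x|^2)^{J-3/2}$. With $(s)_i=s(s+1)\cdots(s+i-1)$, put $c_J=4^J(\frac32-J)_{2J}\ne0$. We claim that
\begin{equation}\label{bubble}
(-\Delta)^Jh=c_J(1+|x|^2)^{-J-3/2},\qquad P(D)h=c_JP(x)(1+|x|^2)^{-J-3/2}.
\end{equation}
By analyticity, it suffices to check the first identity near zero. It follows there from the binomial series and the formulas
$$
\Delta^J|x|^{2i+2J}=4^J\frac{(i+J)!}{i!}(i+\tfrac32)_J|x|^{2i},\qquad
(\tfrac32-J)_{i+J}(i+\tfrac32)_J=(\tfrac32-J)_{2J}(J+\tfrac32)_i.
$$
The second identity is a case of Hobson's formula $P(D)[G(|x|^2)]=4^JG^{(2J)}(|x|^2)P(x)$. That formula is immediate for the polynomials $(\zeta\cdot x)^{2J}$ with $\zeta\in\mathbb C^3$ and $\zeta\cdot\zeta=0$, which span the harmonic ones.

2. By \eqref{bubble}, a multiple $H$ of $h(x/\sqrt J)$ satisfies
$$
(-\Delta)^JH=f_J:=a_J(1+|x|^2/J)^{-J-3/2},\qquad P(D)H=P(x/\sqrt J)f_J,
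$$
where $a_J$ is chosen so that $\int f_J=1$. Since $f_J\ge a_Je^{-3|x|^2}$, the numbers $a_J$ are bounded. Hence $f_J\le C(1+|x|^2/4)^{-4}$ for $J\ge4$. With $s=1+|x|^2/J$, \eqref{addition} gives
$$
|P(D)H|=a_J(1-1/s)^Js^{-3/2}\le Ce^{-J/s}s^{-3/2}.
$$
As $1+|x|^2\le Js$, we conclude that
\begin{equation}\label{spread}
(1+|x|)^\beta|P(D)H|\le CJ^{\beta-3/2}(J/s)^{(3-\beta)/2}e^{-J/s}\le CJ^{\beta-3/2}.
\end{equation}

3. For $0<\eta<1$, let $\Phi$ be the convolution of $\Gamma$ with $\eta^{2J-3}H(\cdot/\eta)$. Since $\|\Gamma(\cdot-y)-\Gamma\|\le C|y|(1+|y|)^\beta$,
$$
\|(-\Delta)^J\Phi-\Gamma\|\le\int f_J(y)\,\|\Gamma(\cdot-\eta y)-\Gamma\|\,dy\le C\eta
$$
uniformly in $J\ge4$. Letting the derivative in the norm fall on $\Gamma$, we also get $\|P(D)\Phi\|\le C\eta^{-3}J^{\beta-3/2}$ from \eqref{spread}. Choose $\eta$ small and then $J$ large, so that both quantities are at most $\varepsilon/2$.

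4. We have $|D^i\Phi|\le C_i(1+|x|)^{2J-3-i}$ for all $i\ge0$, with constants depending on $J$ and $\eta$. Take $\phi=\zeta(\cdot/N)\Phi$, where $\zeta\in C_c^\infty(B_1)$ equals one on $B_{1/2}$. The derivatives of $\Phi-\phi$ of orders $2J$ and $2J+1$ vanish in $B_{N/2}$ and are $O(|x|^{-3})$, uniformly in $N$. The cutoff therefore changes the two norms by $O(N^{\beta-3})$, and it suffices to take $N$ large.
\end{proof}

The following is a special case of the description of higher order null Lagrangians in \cite{BCO}.

\begin{lem}\label{null}
There is a linear combination $L_0$ of $2\times2$ minors such that, for every scalar function $V$, the map $u'=(\partial^\mu V)_{|\mu|=2J-1}$ satisfies
$$
L_0(Du')=|(-\Delta)^JV|^2-|P(D)V|^2.
$$
The identity is algebraic in the derivatives $T_\alpha=\partial^\alpha V$, $|\alpha|=2J$.
\end{lem}

\begin{proof}
The right side is a quadratic form $\sum c_{\alpha\alpha'}T_\alpha T_{\alpha'}$. By \eqref{addition} it vanishes when $T_\alpha=\xi^\alpha$. So the coefficients with a given value of $\alpha+\alpha'$ sum to zero, and the form is a combination of differences $T_\alpha T_{\alpha'}-T_{\tilde\alpha}T_{\tilde\alpha'}$ with $\alpha+\alpha'=\tilde\alpha+\tilde\alpha'$. One can pass from $(\alpha,\alpha')$ to $(\tilde\alpha,\tilde\alpha')$ by exchanging one index at a time. Each difference is thus a sum of terms $T_{\mu+e_i}T_{\mu'+e_j}-T_{\mu+e_j}T_{\mu'+e_i}$, and these are minors of $Du'$.
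\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
1. Apply Lemma \ref{profile} with $\varepsilon=1/(4C_1)$. Choose $N\ge3$ with $\phi\in C_c^\infty(B_N)$, and then $R$ satisfying \eqref{memory}. This order of choices is possible because $C_1$ does not depend on $N$ or $R$. Define
$$
V(x)=\sum_a\ell^{(2J-\gamma)|a|}\,\phi\big(\ell^{-|a|}(x-p_a)\big)\otimes e_{\col(a)},
$$
so that $\partial^\alpha V=S(\partial^\alpha\phi)$ for $|\alpha|=2J$. The terms of level $k$ are supported in a set of measure at most $C\ell^{k(3-d)}$, and their sum has $H^{2J+1}$ norm at most $C\ell^{k(1-d-2\gamma)/2}$. By \eqref{exponents}, $V\in H^{2J+1}(\R^3)$. Let
$$
u=(u^0,u'),\qquad u^0=\tfrac12(x_1^2+x_2^2)-x_3^2,\qquad u'=(\partial^\mu V)_{|\mu|=2J-1},
$$
and let $m$ be the number of components of $u$. Then $u\in H^2_\loc(\R^3;\R^m)$, and $u$ is smooth off $K$.

Define $L(M^0,M')=|M^0|^2+L'(M')$, where $L'$ is the sum of the forms $L_0$ over the scalar components of $V$. Since $u^0$ is harmonic and minors are null Lagrangians, $\Div DL(Du)=0$ weakly in $\R^3$.

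2. Fix $x,y\notin K$, and write $[G]=G(x)-G(y)$ and $\rho=\rho(x,y)$. We have $|x-y|\le|[Du^0]|\le2|x-y|$. By \eqref{lip} and the choice of $\varepsilon$,
$$
|x-y|+|[S((-\Delta)^J\phi)]|\ge\tfrac34\rho,\qquad|[S(P(D)\phi)]|\le\tfrac14\rho.
$$
Lemma \ref{null} then gives
$$
L([Du])=|[Du^0]|^2+|[S((-\Delta)^J\phi)]|^2-|[S(P(D)\phi)]|^2\ge\Big(\frac9{32}-\frac1{16}\Big)\rho^2.
$$
On the other hand, \eqref{lip} applied to each $\partial^\alpha\phi$ gives $|[Du]|\le C\rho$. Here and below, constants may depend on all the choices made. Thus \eqref{goal} holds. Since $L([Du])\le C|[Du]|^2$, we also have
\begin{equation}\label{compare}
c\,\rho(x,y)\le|Du(x)-Du(y)|\le C\rho(x,y).
\end{equation}

3. By \eqref{compare} with $y$ fixed and the last assertion of Lemma \ref{twopoint}, $|Du(x)|\to\infty$ as $r(x)\to0$ and as $|x|\to\infty$. This proves (iii) for $n=3$, and it shows that $\cS:=Du(\R^3\setminus K)$ is closed. For $x\notin K$ define
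$$
\Xi(z)=Du\big(x+\tfrac12r(x)^{1+\gamma}z\big),\qquad|z|<1.
$$
On the ball used here, $r$ is comparable to $r(x)$. Only levels with $N\ell^k>r$ contribute to $V$, so $|D^{j+1}u|\le C_jr^{-j-\gamma}$ for $j\ge1$. Hence $|D^j\Xi|\le C_jr(x)^{(j-1)\gamma}\le C_j$. By \eqref{sep} and \eqref{compare}, there is $c>0$, independent of $x$, such that $|\Xi(z)-\Xi(z')|\ge c|z-z'|$ and $\cS\cap B_c(Du(x))\subset\Xi(B_1)$.

Lemma \ref{extension} now provides an integrand $F$ satisfying (i) with $DF=DL$ on $\cS$. So $DF(Du)=DL(Du)$ almost everywhere, and (ii) follows.

4. For $n>3$, regard $u$ as independent of the last $n-3$ variables and use the integrand $F(M_1)+\frac12|M_2|^2$, where $M_1$ consists of the first three columns and $M_2$ of the others.

Finally, let $\xi$ be the minimum point of $\psi$. Then $v(x,t)=u(x)+t\xi$ is a weak solution of \eqref{pde} in $B_2\times(0,T)$, with
$$
\Sigma=\big((K\times\R^{n-3})\cap B_2\big)\times(0,T).
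$$
This set is covered by $C\ell^{-k(n-1+d)}$ cylinders of radius $\ell^k$, so $\cP^{n-1+d}(\Sigma)<\infty$. Consider the measure on $K$ that gives mass $2^{-|a|}$ to each $K_a$. Its product with Lebesgue measure in the remaining variables gives positive mass to $\Sigma$, and mass at most $Cs^{n-1+d}$ to each cylinder of radius $s$. Hence $\cP^{n-1+d}(\Sigma)>0$.
\end{proof}

\appendix
\section{A convex extension}

The lemma below is a version of the extension step in \cite{SY1,SY2}, with bounds that are uniform along an unbounded set.

\begin{lem}\label{extension}
Let $\cS$ be a nonempty closed subset of $\M^{m\times3}$, and let $L$ be a quadratic form. Suppose there are positive constants $\kappa,c,C_1,C_2,\dots$ such that:
\begin{enumerate}
\item[(a)] $L(W-Y)\ge3\kappa|W-Y|^2$ for all $W,Y\in\cS$;
\item[(b)] for each $Y\in\cS$ there is a smooth map $\Xi:B_1\subset\R^3\to\cS$ with $\Xi(0)=Y$,
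$$
|D^j\Xi|\le C_j\ \ (j\ge1),\qquad|\Xi(z)-\Xi(z')|\ge c|z-z'|,\qquad\cS\cap B_c(Y)\subset\Xi(B_1).
$$
\end{enumerate}
Then there is $F\in C^\infty(\M^{m\times3})$ with $D^2F\ge\kappa I$, with bounded derivatives of each order $\ge2$, and with $DF=DL$ on $\cS$.
\end{lem}

\begin{proof}
1. Let $\mathcal N_s=\{\dist(\cdot,\cS)<s\}$. Suppose $Y\in\cS$ and $|X-Y|<s$, with $s$ small. By (b), every point of $\cS$ nearest to $X$ has the form $\Xi(z)$ with $|z|\le2s/c$. On $\{|z|<3s/c\}$, the function $z\mapsto|X-\Xi(z)|^2$ has Hessian at least $c^2I$. So the nearest point is unique. By the implicit function theorem, $\dist^2(\cdot,\cS)$ is smooth in $\mathcal N_s$, with bounded derivatives of each order.

Now let $X=Y+\nu\in\mathcal N_s$, where $Y$ is the nearest point. Then $\nu$ is orthogonal to the range of $D\Xi(0)$, and
\begin{equation}\label{reach}
|\nu\cdot(W-Y)|\le C|\nu||W-Y|^2\qquad(W\in\cS).
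\end{equation}
This follows from Taylor's formula for $\Xi$ if $|W-Y|<c$, and it is trivial otherwise.

2. Let $q=L-\kappa|\cdot|^2$. By (a) and Young's inequality, there is $a>0$ such that
$$
q(W-Y+E)+a|E|^2\ge\kappa|W-Y|^2\qquad\text{for all }W,Y\in\cS\text{ and all }E.
$$
Put $H=q+a\dist^2(\cdot,\cS)$. Let $X=Y+\nu$ be as above and let $Z$ be arbitrary. Choose $W\in\cS$ nearest to $Z$ and set $E=Z-X-(W-Y)$, so that $Z-W=E+\nu$. Since $DH(X)=Dq(X)+2a\nu$,
\begin{align*}
H(Z)-H(X)-DH(X)\cdot(Z-X)&=q(W-Y+E)+a|E|^2-2a\,\nu\cdot(W-Y)\\
&\ge(\kappa-2aCs)|W-Y|^2
\end{align*}
by \eqref{reach}. Decrease $s$ so that the right side is nonnegative. Then the convex envelope $G$ of $H$ is finite and equals $H$ on $\mathcal N_s$.

3. The function $\dist^2(\cdot,\cS)-|\cdot|^2$ is concave. So $H-\frac{\Lambda_0}2|\cdot|^2$ is concave for some $\Lambda_0$. For each $Z$, the function
$$
X\mapsto\tfrac12\big(G(X+Z)+G(X-Z)\big)-\tfrac{\Lambda_0}2|Z|^2
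$$
is therefore a convex minorant of $H$, and so it is at most $G$. Hence $0\le D^2G\le\Lambda_0I$.

4. Let $G_\eta$ be the mollification of $G$ at scale $\eta<s/2$ by a nonnegative even kernel. It is convex, and its derivatives of each order $\ge2$ are bounded. On $\mathcal N_s$, the derivatives of $G=H$ of each order $\ge2$ are bounded too. Thus $|D^j(G-G_\eta)|\le C_j'\eta^2$ on $\mathcal N_{s/2}$ for all $j\ge0$.

Let $\zeta$ be a smooth function of $\dist^2(\cdot,\cS)$ that equals one on $\mathcal N_{s/4}$ and is supported in $\mathcal N_{s/2}$. Define
$$
F=G_\eta+\zeta(G-G_\eta)+\kappa|\cdot|^2.
$$
Then $F$ is smooth, its derivatives of each order $\ge2$ are bounded, and $D^2F\ge(2\kappa-C\eta^2)I\ge\kappa I$ for small $\eta$. On $\mathcal N_{s/4}$ we have $F=L+a\dist^2(\cdot,\cS)$, so $DF=DL$ on $\cS$.
\end{proof}

\end{document}
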